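\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{mainthm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}

\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\PMod}{\mathrm{PMod}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\B}{\mathcal B}
\newcommand{\M}{\mathcal M}
\newcommand{\T}{\mathcal T}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\OO}{\mathcal O}
\newcommand{\pp}{\mathfrak p}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\head}[1]{\medskip\noindent\textbf{#1}}
\newcommand{\step}[1]{\smallskip\noindent\emph{#1}}

\title{Exotic geometric representations of the braid groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
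\maketitle

\head{Abstract:}
The known classification theorems suggest that an irreducible homomorphism with infinite image from a braid group on at least five strands to a mapping class group should be cyclic or come from a branched cover of the sphere. We show that this is false. For $n=6,8,10$ we embed the mapping class group of the sphere with $n$ marked points in the mapping class group of a closed surface. The image is irreducible, and no branched cover induces the embedding, even on a subgroup of finite index.

It follows that the braid groups $\B_5,\dots,\B_{10}$ have irreducible representations of a new kind. It also follows that there are non-constant holomorphic maps $\M_2\to\M_g$ which are not covering constructions, branched or unbranched. The examples come from totally geodesic divisors in three Deligne--Mostow ball quotients.

\head{Keywords:} braid group, mapping class group, geometric representation, branched cover, moduli space, ball quotient.

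\head{AMS Subject Classification:} Primary 20F36, 57K20. Secondary 14H10, 32G15.

\section{Introduction}

Homomorphisms from braid groups to mapping class groups have been classified in several ranges. In 2011, Castel [Ca] treated $\B_n$, $n\geqslant 6$, for targets of genus at most $n/2$: up to transvection, a non-cyclic homomorphism comes from the double branched cover of the disk. In 2020, Chen and Mukherjea [ChMu] roughly doubled this range for large $n$. In 2026, De Pool, Huxford, Minahan and Schillewaert [DHMS] removed every bound when the target is a braid group: for $n\geqslant5$, an irreducible non-cyclic homomorphism $\B_n\to\B_m$ is an automorphism modulo the center. There are parallel theorems for sources of higher genus, by Aramayona and Souto [ArSo] and by De Pool [DP].

These results support a principle attributed to Mirzakhani, according to which homomorphisms between mapping class groups are induced by operations on the surfaces. In their work on braid groups, Chen and Mukherjea state the expectation that all injective homomorphisms arise from constructions such as embeddings and covers. We give irreducible injections, with closed target, which are not induced by any cover.

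\subsection{The objects involved}

\head{The surfaces.} We write $\Sigma_g$ for the closed oriented surface of genus $g$, and $S_n$ for the sphere with $n$ marked points. The group $\Mod(S_n)$ may permute the marked points, and $\PMod(S_n)$ fixes each of them. The Teichm\"uller spaces are $\T_g$ and $\T_{0,n}$. Collapsing the boundary of the disk identifies the quotient of $\B_{n-1}$ by its center with the stabilizer of a marked point in $\Mod(S_n)$.

\head{Irreducible and holomorphic representations.} A homomorphism to $\Mod(\Sigma_g)$ is \emph{irreducible} if its image preserves no non-empty multicurve. A homomorphism $\rho:\Mod(S_n)\to\Mod(\Sigma_g)$ is \emph{holomorphic} if there is a non-constant $\rho$-equivariant holomorphic map $\T_{0,n}\to\T_g$.

\head{Lifts.} Let $\Gamma$ be a subgroup of $\Mod(S_n)$. A homomorphism $\rho:\Gamma\to\Mod(\Sigma_g)$ is a \emph{lift} if there is a finite branched cover $\pi:\Sigma_g\to S_n$, branched only over marked points, such that for each $\gamma\in\Gamma$ some representative of $\rho(\gamma)$ covers some representative of $\gamma$. We put no condition on the degree of $\pi$, on its regularity, or on its effect on orientations. For a subgroup of $\B_n$, lifts are defined in the same way through $\B_n\to\Mod(S_{n+1})$.

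\head{Exotic representations.} A homomorphism $\rho:\Mod(S_n)\to\Mod(\Sigma_g)$ is \emph{exotic} if, for every $n'\geqslant n$, the composition of $\rho$ with the forgetful map $\PMod(S_{n'})\to\PMod(S_n)$ fails to be a lift on every subgroup of finite index. Thus a cover may use additional branch points and still cannot induce $\rho$.

\subsection{The main theorem}

\begin{mainthm}[Exotic embeddings of $\Mod(S_n)$]\label{thm:main}
Let $n\in\{6,8,10\}$. For infinitely many $g$, there is a homomorphism
\[\rho:\Mod(S_n)\longrightarrow\Mod(\Sigma_g)\]
which is injective, holomorphic, irreducible and exotic.
\end{mainthm}

The idea is as follows. To $n$ points $x_1,\dots,x_n$ of $\PP^1$ we attach a further point $y$, determined up to finitely many choices. For instance, when $n=8$ we take a curve of genus $2$ with a map of degree $3$ to $\PP^1$ branched over the $x_i$, and $y$ is the image of a Weierstrass point. As the $x_i$ move, $y$ sometimes runs into one of them, so it cannot serve as a marked point of the sphere. We find a branched cover $Y$ of the sphere, invariant under all of $\Mod(S_n)$, to which the points $y$ lift without ever running into each other. We can then branch over them.

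The existence of $Y$ rests on a variant of an observation of Heckman and Looijenga [HeLo]: the binary forms of degree $12$ which are a square plus a cube make up a totally geodesic divisor in a Deligne--Mostow ball quotient. See Vakil [Va] for the relation of this divisor with trigonal curves. We separate the branches of such a divisor in a congruence cover, as Millson does in [Mi]. Branching along a multisection is the device of Kodaira and Parshin.

\subsection{Consequences}

Theorem \ref{thm:main} yields:
\begin{itemize}
\item[(i)] for $5\leqslant m\leqslant10$, irreducible representations of $\B_m$ which are not transvections of lifts (Theorem \ref{thm:braid});
\item[(ii)] holomorphic maps $\M_2\to\M_g$ which answer negatively, in genus $2$, a question of McMullen recorded by Farb, even in its version with branched covers (Theorem \ref{thm:moduli}).
\end{itemize}

\subsection{Outline}

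Section \ref{sec:cor} derives these consequences and compares them with earlier work. Sections \ref{sec:point} to \ref{sec:exotic} prove Theorem \ref{thm:main}. The appendix states the results (A1)--(A8) which we take from the literature.

\section{Corollaries of Theorem \ref{thm:main}: Theorems \ref{thm:braid} and \ref{thm:moduli}}\label{sec:cor}

\subsection{Representations of the braid groups}

Let $\tau_1,\dots,\tau_{m-1}$ be the standard generators of $\B_m$. Following [Ca], a \emph{transvection} of a representation $\rho$ is a representation $\tau_i\mapsto\rho(\tau_i)w$, where $w$ centralizes the image of $\rho$.

\begin{mainthm}[Exotic representations of $\B_m$]\label{thm:braid}
Let $5\leqslant m\leqslant 10$. For infinitely many $g$, there is an irreducible homomorphism $\B_m\to\Mod(\Sigma_g)$, whose image is not virtually cyclic, and no transvection of which is a lift on a subgroup of finite index. If $m$ is odd, its kernel is the center of $\B_m$.
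\end{mainthm}

\begin{proof}
If $m$ is odd, compose $\B_m\to\Mod(S_{m+1})$ with an embedding from Theorem \ref{thm:main}. If $m$ is even, use the surjection $\B_m\to\Mod(S_m)$ instead. An infinite irreducible subgroup of $\Mod(\Sigma_g)$ which is not virtually cyclic contains two independent pseudo-Anosov classes [Iv]. Hence its subgroups of finite index are irreducible and have finite centralizer. This applies to the image of $\B_m$. A transvection therefore agrees with our representation on a subgroup of finite index. It cannot be a lift there, by the definition of an exotic representation with $n'=m+1$.
\end{proof}

\subsection{Holomorphic maps between moduli spaces}

A branched cover $\pi:\Sigma_g\to S_n$ defines a map $\pi^*:\T_{0,n}\to\T_g$ by pulling back complex structures. Recall that $\T_2=\T_{0,6}$. Every cover of a curve of genus $2$, unbranched or branched at Weierstrass points, gives a map of this form.

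\begin{mainthm}[Maps which are not covering constructions]\label{thm:moduli}
For infinitely many $g$, there is a non-constant holomorphic map of orbifolds $\M_2\to\M_g$ whose lift $F:\T_{0,6}\to\T_g$ is not of the form $\pi^*$. The same holds for the hyperelliptic loci of $\M_3$ and $\M_4$, with $\T_{0,8}$ and $\T_{0,10}$ in place of $\T_{0,6}$.
\end{mainthm}

\begin{proof}
The hyperelliptic mapping class group of genus $n/2-1$ acts on $\T_{0,n}$ through its quotient $\Mod(S_n)$. So the equivariant map $F$ of Theorem \ref{thm:main} descends. Suppose $F=\pi^*$. For $\gamma$ in a suitable subgroup of finite index, both $\rho(\gamma)$ and some lift of $\gamma$ through $\pi$ lie in the level $3$ subgroup of $\Mod(\Sigma_g)$. They agree on the image of $F$, and the level $3$ subgroup acts freely on $\T_g$. So they are equal, and $\rho$ is not exotic, a contradiction.
\end{proof}

\head{Comparison with earlier results.}
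\begin{itemize}
\item McMullen's question [Fa, Question 4.5] asks whether all non-constant holomorphic maps $\M_h\to\M_g$ come from covers. For $h\geqslant4$ and $g\leqslant 3\cdot2^{h-3}$, the identity is the only such map [DPSo]. Theorem \ref{thm:moduli} settles the case $h=2$.
\item Isometric embeddings of Teichm\"uller spaces of dimension at least $2$ are covering constructions [BeSe]. By Theorem \ref{thm:main}, equivariance under an injective homomorphism cannot replace the isometry hypothesis.
\item For $m\leqslant4$, the group $\B_m$ surjects onto $\ZZ/2*\ZZ/3$, and pure braid groups surject onto free groups. So these groups have many non-injective representations for elementary reasons. Theorem \ref{thm:braid} concerns the whole braid group, for values of $m$ to which [DHMS] applies, as does [Ca] when $m\geqslant6$.
\end{itemize}
We do not know whether exotic representations of $\B_m$ exist for $m\geqslant11$. Our examples say nothing about Mirzakhani's principle for sources of large genus. The genera $g$ we obtain are very large, and we do not estimate them.

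\part*{Proof of Theorem \ref{thm:main}}

\head{Summary of the notation}
\begin{itemize}
\item The integers $n,N,k,q,\kappa$ are given by one row of the table
\[
\begin{array}{c|cccc}
n&N&k&q&\kappa\\ \hline
6&4&2&4&4\\
8&6&4&3&6\\
10&6&2&3&2
\end{array}
\]
We set $\mu=1/N$, $\mu_0=k/N$ and $\zeta=\exp(2\pi i/N)$. Then $n\mu+\mu_0=2$ and $1-\mu_0-\mu=1/\kappa$.

\item $M$ is the manifold of $n$-element subsets $x=\{x_1,\dots,x_n\}$ of $\PP^1$. The quotient of $\pi_1(M)$ by the image of $\pi_1(\PGL_2(\CC))$ is $\Mod(S_n)$.

\item For $x\in M$ and $y\notin x$, the curve $C$ is the smooth projective model of
\[w^N=\Delta(z),\qquad \Delta(z)=(z-y)^k\prod_{i=1}^n(z-x_i).\]
Polynomials in $z$ are read as binary forms when a point lies at infinity.

\item $V\subset H^1(C,\CC)$ is the eigenspace on which $w\mapsto\zeta w$ acts by $\zeta^{-1}$. It contains the class $\omega$ of the holomorphic form $dz/w$, and the lattice $\Lambda=V\cap H^1(C,\ZZ[\zeta])$. The Hermitian form $\langle a,b\rangle$ is the positive multiple of $i\int a\wedge\bar b$ by $1$ if $N=4$, and by $\sqrt3$ if $N=6$. It takes values in $\ZZ[\zeta]$ on $\Lambda$.

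\item If $a\in V$ is not isotropic, $e_a$ is the orthogonal projection onto $\CC a$. We put
\[c(a,b)=\tr(e_ae_b)=\frac{|\langle a,b\rangle|^2}{\langle a,a\rangle\langle b,b\rangle}.\]
\end{itemize}
The pair $(x,y)$ determines $C$ up to deck transformations, and these act on $V$ by scalars. So the lines and the endomorphisms of $\Lambda$ form local systems on $\{(x,y):y\notin x\}$, which are equivariant under $\PGL_2(\CC)$.

\head{Outline of the proof.} Section \ref{sec:point} constructs the point $y$, along with a flat line of $V$ orthogonal to $\omega$. Section \ref{sec:multi} reduces this line modulo a prime, and obtains a multisection of a family of covers of $\PP^1$. Section \ref{sec:rep} defines $\rho$ and proves that it is injective. Section \ref{sec:exotic} proves that it is exotic.

\section{An extra point}\label{sec:point}

\begin{prop}[The extra point]\label{prop:point}
There are a connected finite unramified cover $\widetilde M\to M$ and a holomorphic map $y:\widetilde M\to\PP^1$, both $\PGL_2(\CC)$-equivariant, with the following properties.
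\begin{itemize}
\item[(i)] The open set $\widetilde M^0$ where $y\notin x$ is not empty.
\item[(ii)] Over $\widetilde M^0$ there is a flat line $\CC v\subset V$, spanned by a primitive vector $v\in\Lambda$, such that $\langle\omega,v\rangle=0$.
\end{itemize}
\end{prop}

\begin{proof}
We first construct $\widetilde M$ and $y$ satisfying (i), together with binary forms $A$ and $B$, of degrees $2N/q$ and $N$, such that
\begin{equation}\label{eq:AB}
B^2-A^q\ \text{ is a non-zero multiple of }\ (z-y)^k\prod(z-x_i).
\end{equation}
The pair $(A,B)$ will be canonical up to rescalings $(\lambda A,\lambda'B)$ with $\lambda^q=\lambda'^2$, and can be chosen locally holomorphic on $\widetilde M$. Each construction commutes with M\"obius transformations.

\step{Case $n=6$.} Order the points. Let $T$ be the curve $u^2=Q(z)=\prod_{i\leqslant4}(z-x_i)$, of genus $1$, and let $H$ be the class of a fiber of $z$. Choose $p_5,p_6\in T$ over $x_5,x_6$, and then $p_0\in T$ with $2p_0+p_5+p_6\sim2H$. These choices, modulo the involution of $T$, form a finite unramified cover of $M$. Let $\widetilde M$ be a component, and let $y=z(p_0)$. The point $y$ moves when $x_5$ alone moves, and also when $x_6$ alone moves. This gives (i).

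The divisor $2p_0+p_5+p_6$ is cut out by a section $A(z)+\lambda u$, with $A$ quadratic. It is not a sum of two fibers of $z$, because $x_5\neq x_6$. So we may take $\lambda=1$. The norm $R=A^2-Q$ is then a non-zero multiple of $(z-y)^2(z-x_5)(z-x_6)$. With $B=Q-R$ we get $B^2-A^4=-4QR$, which is \eqref{eq:AB}.

\step{Cases $n=8$ and $n=10$.} The connected covers $z:T\to\PP^1$ of degree $3$ with simple branching over $x$ form a Hurwitz space, which is finite and unramified over $M$. The genus of $T$ is $2$ if $n=8$, and $3$ if $n=10$. We shall write $T$ as
\begin{equation}\label{eq:cubic}
c_0(z)u^3+c_1(z)u^2+c_2(z)u+c_3(z)=0,\qquad c_0=(z-y)^{k/2}.
\end{equation}

If $n=8$, choose also a Weierstrass point $o\in T$, and set $y=z(o)$. Let $u$ be a function of degree $2$ with a double pole at $o$. The map $(z,u)$ is birational onto a curve of $\PP^1\times\PP^1$ of arithmetic genus $2$, so it is an embedding. This gives \eqref{eq:cubic}, with all $c_j$ quadratic.

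If $n=10$, then $T$ is not hyperelliptic, by the Castelnuovo--Severi inequality. By Riemann--Roch, the pencil defining $z$ is $|K_T-o|$ for a unique point $o$. Set $y=z(o)$. Thus $T$ is a plane quartic and $z$ is the projection from $o$. This gives \eqref{eq:cubic}, with $\deg c_j=j+1$.

In both cases, the pairs formed by a curve and a pencil of degree $3$ depend on $n-3$ parameters, so a general pair has simple branching. The fiber through $o$ is reduced for a general pair. Indeed, if $n=8$ it is $o+P+P'$ with $P,P'$ general. If $n=10$ it consists of $o$ and the two residual points of a general tangent line. So we may choose a component $\widetilde M$ satisfying (i). Now put
\[A=4^{1/3}(c_1^2-3c_0c_2),\qquad B=2c_1^3-9c_0c_1c_2+27c_0^2c_3.\]
These forms have degrees $4$ and $6$. They are unchanged by translations of $u$, and are rescaled when $u$ or the equation is rescaled. We have $B^2-A^3=-27c_0^2\,\mathrm{disc}$, where $\mathrm{disc}$ is the discriminant of the cubic \eqref{eq:cubic}. This discriminant is a non-zero form of degree $n$ vanishing at the $n$ branch points, and \eqref{eq:AB} follows.

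\step{The flat line.} We argue as in [HeLo]. Over $\widetilde M^0$, write $C$ as $w^N=B^2-A^q$. Let $E$ be the fixed curve $\eta^2=\xi^q+1$, of genus $1$. The formulas
\[\xi=A/w^{N/q},\qquad \eta=B/w^{N/2}\]
define a map $\varphi:C\to E$. It is not constant, since otherwise $\Delta$ would be a square or a $q$-th power, whereas it has simple roots. The automorphism $w\mapsto\zeta w$ covers an automorphism of $E$ which multiplies the holomorphic form $d\xi/\eta$ by $-\zeta^{-N/q}=\zeta$. So the $\zeta^{-1}$-eigenline of $H^1(E,\CC)$ has type $(0,1)$. It is defined over $\mathbb Q(\zeta)$. Its image under $\varphi^*$ is a line of $V$ of type $(0,1)$, hence orthogonal to $\omega$. This line is flat because $\varphi$ varies continuously. Rescaling $(A,B)$ changes $\varphi$ by an automorphism of $E$ preserving the eigenline. So the line is well defined on all of $\widetilde M^0$.
\end{proof}

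Since $\widetilde M^0$ is connected, $\langle v,v\rangle$ is a constant integer. It is negative by (A1).

\section{A family of covers with an extra multisection}\label{sec:multi}

\head{Hypotheses.} We keep $\widetilde M$, $y$ and $v$ from Proposition \ref{prop:point}. Let $r$ be a root, as defined in (A2). Put
\[\ell=\langle v,v\rangle\langle r,r\rangle\in\ZZ_{>0},\qquad\varepsilon=10^{-4}.\]
Let $p\equiv1\pmod N$ be a prime larger than $\ell$ and $\langle v,v\rangle^2$, and let $\pp$ be a prime of $\ZZ[\zeta]$ above $p$. We shall discard finitely many further values of $p$ as we go.

\subsection{The covers $Y_x$}

Let $\Omega$ be the set of idempotent endomorphisms of rank one of $\Lambda/\pp\Lambda\cong\FF_p^{\,n-1}$. The projections $e_v$ and $e_r$ reduce to elements $\bar e_v$ and $\bar e_r$ of $\Omega$. The sets $\Omega$ are the fibers of a finite unramified cover of $\{(x,y):y\notin x\}$. Complete it to a branched cover
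\[\Y\longrightarrow M\times\PP^1.\]
Over the divisor $y=x_i$ it has local coordinates $(x,(y-x_i)^{1/e})$, where $e$ divides $\kappa$. Hence $\Y\to M$ is a smooth family of compact curves $Y_x$, each a cover of $\PP^1$ of degree $|\Omega|$ branched over $x$. It is equivariant under $\PGL_2(\CC)$.

\begin{lem}
If $p$ is large, $Y_x$ is connected.
\end{lem}

\begin{proof}
Let $G\subset\mathrm U(\Lambda)$ be generated by the reflections associated with a standard system of arcs from $y$ to the $x_i$. Its projective image is the monodromy of $\PP^1\smallsetminus x$. This is a non-trivial normal subgroup of the lattice of (A4), so it is Zariski dense by Borel's density theorem. Determinants of elements of $G$ are roots of unity. So $G\cap\mathrm{SU}(\Lambda)$ has finite index in $G$, and is Zariski dense in the special unitary group. By (A5), it surjects onto $\mathrm{SL}(\Lambda/\pp\Lambda)$ for large $p$. This group is transitive on $\Omega$.
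\end{proof}

\head{Exposed points and safe points.} A point $P\in Y_x$ over $x_i$ is an orbit in $\Omega$ of the local monodromy, which is the reflection in a root $r$. The number $c(P)=\tr(\bar e\,\bar e_r)\in\FF_p$ is the same for all $\bar e$ in this orbit, and is locally constant as $x$ varies. We call $P$ \emph{exposed} if
\[c(P)\in\{0,\ 1/\ell,\ \dots,\ (\ell-1)/\ell\}\pmod p,\]
and \emph{safe} otherwise. A point with $c(P)=1$ is safe, because $p>\ell$.

\begin{lem}[Exposed points are rare]\label{lem:rare}
If $p$ is large, the ramification indices of the exposed points over $x_i$ sum to at most $\varepsilon|\Omega|$.
\end{lem}

\begin{proof}
Choose coordinates in which $\bar e_r$ is the projection on the first axis. Write $\bar e=a\otimes\lambda$ with $\lambda(a)=1$, so that $\tr(\bar e\,\bar e_r)=a_1\lambda_1$. Suppose that $a_1\neq0$ and that $a$ is not on the first axis. Then $a_1\lambda_1$ is a non-constant affine function of $\lambda$, so its values are equidistributed. The other lines $\FF_pa$ have proportion at most $2/p$. Hence each value of the trace is taken on at most $3|\Omega|/p$ elements. It suffices that $3\ell/p\leqslant\varepsilon$.
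\end{proof}

\subsection{The extra multisection}

The pair $(y,\bar e_v)$ defines a holomorphic map $s:\widetilde M^0\to\Y$ over $M$.

\begin{prop}[The extra points never collide]\label{prop:Z}
The map $s$ extends holomorphically to $\widetilde M$. Its image $Z\subset\Y$ is a finite unramified cover of $M$, and contains no safe point.
\end{prop}

\begin{proof}
Fix $(x^0,y^0)\in M\times\PP^1$. We may assume that all these points are finite.

\step{Step 1: a chart.} If $y^0\notin x^0$, let $W$ be a small ball centered at $(x^0,y^0)$, and put $g=1$. If $y^0=x_i^0$, let $W$ be a small polydisk with coordinates $(x,\theta)$, mapped to $M\times\PP^1$ by $y=x_i+\theta^\kappa$, and let $g$ be the local reflection. Write $0$ for the center of $W$. By (A3), the lattices are identified with a single $\Lambda$ over $W$, and $[\omega]$ is a holomorphic submersion from $W$ to the ball of positive lines. So for $a\neq0$ orthogonal to $\omega(0)$, the set
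\[H_a=\{\langle\omega,a\rangle=0\}\]
is a smooth germ of hypersurface at $0$.

Each $\bar e\in\Omega$ defines a holomorphic map $\psi_{\bar e}:W\to\Y$ over $M\times\PP^1$. Two of these maps agree at $0$ exactly when the two elements are in the same orbit of $g$. Multiplying $\theta$ by the $\kappa$-th roots of unity acts on $\Lambda$ through the powers of $g$.

\step{Step 2: the branches.} Let $m\in\widetilde M$ lie over $x^0$, with $y(m)=y^0$, and let $U$ be a small ball around $m$. If $y^0=x_i^0$, the connected set $U\cap\widetilde M^0$ is sent by $s$ into a single chart $(x,(y-x_i)^{1/e})$ of $\Y$. The last coordinate is bounded, so $s$ extends to $U$. We call the germ $s(U)$ a \emph{branch}. It is the graph of a local section of $\Y\to M$.

Choose an irreducible component of the preimage in $W$ of the graph of $y|_U$. Its part over $\widetilde M^0$ is dense and connected, so the flat line is a constant line $\CC v$ there. The component is then contained in $H_v$, and so equals $H_v$. We conclude that $v$ is orthogonal to $\omega(0)$ and that
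\begin{equation}\label{eq:branch}
s(U)=\psi_{\bar e_v}(H_v)\quad\text{as germs.}
\end{equation}
By rotating the component, we may replace $v$ by any $g^jv$.

\step{Step 3: branches which meet are equal.} Suppose that two branches pass through the same point over $(x^0,y^0)$. We can choose their vectors $v,v'$ so that $\bar e_v=\bar e_{v'}$. Then $c(v,v')\equiv1\pmod p$. Both vectors lie in the negative definite space $\omega(0)^\perp$, and they have the same norm. So $|\langle v,v'\rangle|^2$ is an integer between $0$ and $\langle v,v\rangle^2$, congruent to $\langle v,v\rangle^2$ modulo $p$. As $p>\langle v,v\rangle^2$, equality holds in the Cauchy--Schwarz inequality. Hence $\CC v=\CC v'$, and the branches are equal by \eqref{eq:branch}. Therefore $Z\to M$ is a finite unramified cover.

\step{Step 4: branches avoid the safe points.} Suppose that a branch passes through a point $P$ over $x_i^0$, and let $r$ be the root of $g$. Along $\theta=0$ the positive line $[\omega]$ is fixed by $g$, so it is orthogonal to $r$. Thus $H_r=\{\theta=0\}$. Since $H_v\neq\{\theta=0\}$, the vectors $v$ and $r$ of $\omega(0)^\perp$ are not proportional. Hence $0\leqslant c(v,r)<1$. Moreover $\ell\,c(v,r)$ is an integer, and $c(P)$ is the reduction of $c(v,r)$. So $P$ is exposed.
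\end{proof}

The degree of $Z\to M$ is at most that of $\widetilde M\to M$, which is independent of $p$. We take $p$ so large that
\begin{equation}\label{eq:Zsmall}
\deg(Z\to M)\leqslant\varepsilon|\Omega|.
\end{equation}

\section{The representation and its injectivity}\label{sec:rep}

\head{Hypotheses.} Let $D_x\subset Y_x$ consist of the safe points and the points of $Z$. By Proposition \ref{prop:Z}, the pairs $(Y_x,D_x)$ form a holomorphic family of marked curves over $M$. Fix a fiber $(Y,D)$. The family is $\PGL_2(\CC)$-equivariant, so its monodromy is a homomorphism
\[\rho_0:\Mod(S_n)\longrightarrow\Mod(Y,D),\]
and its classifying map is a $\rho_0$-equivariant holomorphic map from $\T_{0,n}$ to the Teichm\"uller space of $(Y,D)$.

\subsection{Injectivity}

The next proof adapts the ordering argument of Short and Wiest [ShWi].

\begin{prop}\label{prop:inj}
The homomorphism $\rho_0$ is injective.
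\end{prop}

\begin{proof}
We forget the points of $Z$, and prove that the monodromy remains injective.

\step{Step 1: a fixed point.} Remove a small open disk around $x_n$ from the sphere, and choose a base point $y_0$ on its boundary. We view $\B_{n-1}$ as the mapping class group of the remaining disk. Join $y_0$ to $x_n$ inside the small disk, and to $x_1,\dots,x_{n-1}$ by the standard arcs. Let $r_1,\dots,r_n$ be the corresponding roots, and $g_1,\dots,g_n$ the reflections.

The sheet $\bar e_{r_n}$ over $y_0$ is fixed by $g_n$ and by $\B_{n-1}$. It therefore defines an unramified point $P\in Y$ over $x_n$. This point is safe, since $c(P)=1$. The monodromy of a braid is its lift to $Y$ which is the identity near $P$. Let $Y'$ be obtained from $Y$ by removing the small disk around $P$, and let the other safe points be its marked points. We obtain a homomorphism $\B_{n-1}\to\Mod(Y',\partial Y')$.

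\step{Step 2: arcs from the boundary.} For $i<n$, let $\alpha_i$ be the arc from $x_n$ to $x_i$ through $y_0$. Let $\Theta_i$ be the component of its preimage in $Y$ which contains $P$. The edges of this graph correspond to the orbit of $\bar e_{r_n}$ under $\langle g_i,g_n\rangle$.

We claim that $\Theta_i$ contains a safe point over $x_i$. If $n=6$ or $8$, then $c(r_n,r_i)=1$ by (A2), so the edge $\bar e_{r_n}$ ends at such a point. If $n=10$, then $g_i$ and $g_n$ have order $2$ and $c(r_n,r_i)=1/4$. They generate a dihedral group of order $6$, in which they are conjugate. So $\bar e_{r_i}$ is an edge of $\Theta_i$, and its endpoint over $x_i$ has invariant $1$. The claim follows.

Choose an embedded arc $\beta_i$ in a thin neighborhood of $\Theta_i$, from the base point of $\partial Y'$ to this safe point, avoiding the other marked points. For $j>i$, the half twist $\tau_j$ is supported away from $\alpha_i$. Its lift is therefore the identity near $\Theta_i$, and fixes $\beta_i$. On the other hand, $\tau_i\beta_i$ ends over $x_{i+1}$, so it is not isotopic to $\beta_i$.

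\step{Step 3: ordering.} Isotopy classes of arcs from the base point to marked points carry an invariant total order, by (A6). Suppose for instance that $\tau_i\beta_i>\beta_i$. Let
\[b=w_0\tau_iw_1\cdots\tau_iw_h,\]
where $h\geqslant1$ and the $w_j$ are words in $\tau_{i+1},\dots,\tau_{n-2}$. By induction on $h$ we get $b\beta_i>\beta_i$. The case $\tau_i\beta_i<\beta_i$ is symmetric. By (A6), every non-trivial braid, or its inverse, has this form for some $i$. So $\B_{n-1}\to\Mod(Y',\partial Y')$ is injective.

Replacing the boundary by the marked point $P$ kills only the powers of the boundary twist, which are central. So a braid killed by $\rho_0$ is central. This means that $\ker\rho_0$ meets the stabilizer of $x_n$ trivially. It is then a finite normal subgroup of $\Mod(S_n)$, and is trivial since $n\geqslant5$.
\end{proof}

\subsection{Passing to a closed surface}

We use a cover without deck transformations, following Aramayona, Leininger and Souto [ALS].

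\begin{lem}\label{lem:closed}
If $p$ is large, there is a connected cover $X\to Y$, with ramification index $7$ at every point over $D$ and unramified elsewhere, to which every homeomorphism of $(Y,D)$ lifts uniquely. The induced homomorphism $\Mod(Y,D)\to\Mod(X)$ is injective.
\end{lem}

\begin{proof}
Let $\Pi$ be the fundamental group of the orbifold $Y$ with cone points of order $7$ at $D$. Let $L=\mathrm{PSL}_2(\FF_{13})$. This simple group is generated by its elements of order $7$. By Lemma \ref{lem:rare}, $|D|$ tends to infinity with $p$. So for large $p$ there is a surjection $\Pi\to L$ with torsion-free kernel. To see this, send the handle generators to $1$, and send consecutive pairs of cone generators to generators of $L$ of order $7$ and their inverses. Then send the remaining cone generators, of which there are at least two, to non-trivial elements with product $1$ in a subgroup of order $7$.

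Let $\Pi_1,\dots,\Pi_h$ be all the torsion-free normal subgroups of $\Pi$ with quotient $L$. Since $L$ is simple and non-abelian, $\Pi\to L^h$ is onto. Let $\Pi'$ be the preimage of the normalizer of a Sylow $13$-subgroup of $L^h$. It is its own normalizer, and its conjugacy class is invariant under $\mathrm{Aut}(\Pi)$. It is torsion-free, because its image has order $78^h$, which is prime to $7$. The cover $X$ defined by $\Pi'$ has the required ramification and unique lifts.

Suppose that a mapping class lifts to the identity of $\Mod(X)$. Then it is represented by an automorphism of $\Pi$ which is the identity on $\Pi'$. Subgroups of finite index of $\Pi$ have trivial centralizer, so this automorphism is the identity. Finally, $\Mod(Y,D)\to\mathrm{Out}(\Pi)$ is injective [MaHa].
\end{proof}

Let $g$ now denote the genus of $X$, and define
\[\rho:\Mod(S_n)\xrightarrow{\ \rho_0\ }\Mod(Y,D)\longrightarrow\Mod(X)=\Mod(\Sigma_g).\]
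This homomorphism is injective. By uniqueness of lifts, the covers $X_x\to Y_x$ fit into a holomorphic family $\X\to M$ with monodromy $\rho$. Its classifying map $F:\T_{0,n}\to\T_g$ is not constant, since $\rho$ has infinite image. So $\rho$ is holomorphic, and it is irreducible by (A7).

\head{Ramification of $X$ over the sphere.} Let $f:X_x\to Y_x\to\PP^1$ be the composite map, and $d$ its degree. By the \emph{ramification} of a map on a set we mean the sum of $e-1$ over that set, where $e$ is the ramification index. Suppose that no point of $Z$ in $Y_x$ lies over any $x_i$. By Lemma \ref{lem:rare}, the ramification of $f$ over each $x_i$ is between $\frac67(1-\varepsilon)d$ and $d$. By \eqref{eq:Zsmall}, its ramification over $Z$ is at most $\varepsilon d$. Since $n\geqslant6$, the Riemann--Hurwitz formula gives
\begin{equation}\label{eq:genus}
2g-2\ \geqslant\ \Big(\tfrac{36}{7}(1-\varepsilon)-2\Big)d\ >\ 3(1+\varepsilon)d.
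\end{equation}
In particular $g$ tends to infinity with $p$.

\section{The representation is exotic}\label{sec:exotic}

The map $f$ has branch points outside $x$, so it does not exhibit $\rho$ as a lift. We must exclude every other map $\pi:X_x\to\PP^1$, and the degree of such a map is not bounded in advance. We first construct pluricanonical forms on $X_x$, which force $\pi$ to be strongly ramified. This bounds its degree. We then compare the variations of $f$ and $\pi$.

\subsection{Pluricanonical forms of small area}

\head{Hypotheses.} Fix an index $i\leqslant n$ and distinct points $x_j\in\CC$ for $j\neq i$. Let $x_i=t$ vary, and write $X_t$ and $Y_t$ for the fibers.

\begin{lem}\label{lem:forms}
There are an integer $K>0$ and a holomorphic family of holomorphic $K$-differentials $\sigma_t$ on $X_t$, for $t\in\CC\smallsetminus\{x_j\}$, not identically zero, such that
\[\int_{X_t}|\sigma_t|^{2/K}\ \leqslant\ \mathrm{const}\cdot(1+|t|^2)^{-1/2}.\]
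\end{lem}

\begin{proof}
\step{Step 1: a surface.} Blow up $\PP^1\times\PP^1$, with coordinates $(t,z)$, at the $n-1$ points $(x_j,x_j)$. The strict transforms of the curves $z=t$, $z=x_j$ and $t=x_j$, with the exceptional curves, form a normal crossing divisor. The family $Y_t$ extends to an irreducible normal projective surface $\overline Y$, finite of degree $|\Omega|$ over the blow-up, and branched only over this divisor. Let $\mathcal L$ be the pullback of $\OO(1,1)$, to the blow-up or to $\overline Y$. It is nef, so for $K$ divisible by $6$ the asymptotic Riemann--Roch theorem gives
\begin{equation}\label{eq:RR}
h^0(\overline Y,\mathcal L^{K/6})=|\Omega|K^2/36+o(K^2).
\end{equation}

\step{Step 2: a section vanishing at the exposed points.} The exposed points sweep out curves in $\overline Y$. Let $U$ be an irreducible one. It lies over the strict transform $J$ of one of the curves $z=t$ or $z=x_j$. Let $u$ be the degree of $U\to J$, and $e$ the ramification index along $U$. We have $\mathcal L\cdot J\leqslant2$ and $-J^2\leqslant n-3$. Since the branch divisor has normal crossings, $U$ meets no other component of the preimage of $J$.

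Let $s_J$ be the canonical section of $\OO(J)$. If a section $h$ of $\mathcal L^{K/6}$ vanishes to order exactly $l<K$ along $U$, then $h^e/s_J^{\,l}$ is regular near $U$, by normality. Its restriction to $U$ is a non-zero section of a line bundle of degree
\[u\big(eK\,\mathcal L\cdot J/6-lJ^2\big)\leqslant enuK.\]
So the leading coefficient of $h$ along $U$ cannot vanish at $nuK+1$ given general points of $U$. Raising the order of vanishing from $l$ to $l+1$ therefore imposes at most $nuK+1$ linear conditions.

By Lemma \ref{lem:rare}, the degrees $u$ sum to at most $n\varepsilon|\Omega|$. Vanishing to order $K$ along all the curves $U$ thus imposes at most $n^2\varepsilon|\Omega|K^2+O(K)$ conditions. Now $n^2\varepsilon\leqslant1/100<1/36$. By \eqref{eq:RR}, a non-zero section $h$ with this vanishing exists for large $K$.

\step{Step 3: the differentials.} Let $b=3/(2n-2)\leqslant3/10$, and take $K$ such that $bK$ is an integer. View $h$ as a function in the affine coordinates, and set
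\[\sigma_t=\frac{h\;dz^K}{(z-t)^{2K/3}\prod_{j\neq i}(z-x_j)^{bK}}.\]
Let $\chi(z,t)=|z-t|(1+|z|^2)^{-1/2}(1+|t|^2)^{-1/2}$ be the chordal distance. We have $|h|^{2/K}\leqslant\mathrm{const}\cdot(1+|t|^2)^{1/6}(1+|z|^2)^{1/6}$, and $\frac23+(n-1)b-\frac16=2$. Hence
\[
|\sigma_t|^{2/K}\leqslant\mathrm{const}\cdot(1+|t|^2)^{-1/2}\,\chi(z,t)^{-4/3}\prod_{j\neq i}\chi(z,x_j)^{-2b}\,\frac{|dz|^2}{(1+|z|^2)^2}.
\]
Since $\frac43+2b<2$, the product of the powers of $\chi$ has integral bounded independently of $t$. This proves the estimate. It also shows that $\sigma_t$ is holomorphic away from the fibers over $t$ and the $x_j$.

At a point of these fibers with ramification index $e$ over $\PP^1$, the order of $\sigma_t/h$ is at least $K(e-1)-\frac23Ke=K(e/3-1)$. At the points of $X_t$ over safe points we have $e\geqslant7$, so this order is positive. At the exposed points of $Y_t$ it is at least $-K$, and $h$ vanishes to order at least $K$. So $\sigma_t$ is holomorphic on $X_t$.
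\end{proof}

\subsection{Ramification of a hypothetical cover}

\head{Hypotheses.} From now on we suppose that $\rho$ is not exotic. So there are $n'\geqslant n$ and a subgroup $\Gamma$ of finite index in $\PMod(S_{n'})$ on which $\rho$ is a lift through a cover $\pi$. Shrinking $\Gamma$, we assume that its image lies in the level $3$ subgroup.

\medskip
The cover $\pi$ preserves orientations. Indeed, take a positive Dehn twist about a curve which remains essential in $S_n$. By stable reduction for the family $\X$, the homomorphism $\rho$ sends a power of it to a positive multitwist, which is non-trivial by injectivity. A lift through an orientation-reversing cover would give a negative multitwist.

So $\pi^*:\T_{0,n'}\to\T_g$ is holomorphic. It is equivariant under the same homomorphism of $\Gamma$ as the composition of $F$ with $\T_{0,n'}\to\T_{0,n}$. By (A8), the two maps are equal. Consequently, over a connected finite unramified cover $M'$ of the space of ordered configurations $(x_1,\dots,x_{n'})$, the curves $X_x$ carry a holomorphic family of covers
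\[\pi:X_x\longrightarrow\PP^1,\]
of constant topological type, branched only over $x_1,\dots,x_{n'}$. Let $d'$ be the degree of $\pi$, and $R_i$ its ramification over $x_i$.

\begin{lem}\label{lem:ram}
For every $i\leqslant n$ we have $d'/2\leqslant R_i<\frac23(2g-2)$.
\end{lem}

\begin{proof}
Fix $x_j\in\CC$ for all $j\neq i$ with $j\leqslant n'$, and let $x_i=t$ vary. Let $\delta$ be the degree of the cover $M'$. For each $t$ we then have $\delta$ maps $\pi:X_t\to\PP^1$. Take $\sigma_t$ from Lemma \ref{lem:forms}. For $w\in\CC\smallsetminus\{x_j\}$, put
\[\Phi(t)=\prod_{\pi}\ \prod_{P\in\pi^{-1}(w)}\frac{\sigma_t}{(d\pi)^K}(P).\]
This function is holomorphic for $t\neq w,x_j$. We choose $w$ so that it is not identically zero.

Suppose that $t$ lies outside a fixed small disk around $w$. Then each $\pi$ is unramified over this disk. Apply the sub-mean value inequality to $|\sigma_t/(d\pi)^K|^{2/K}$ on each sheet over it. By Lemma \ref{lem:forms}, every factor of $\Phi$ is at most $\mathrm{const}\cdot(1+|t|^2)^{-K/4}$. So $\Phi$ extends holomorphically across the $x_j$, and vanishes at infinity to order at least $K\delta d'/2$.

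Now let $t$ tend to $w$. Near a point of index $e$ over $t$ there is a fiber coordinate $u$ with $\pi=t+u^e$. The $e$ nearby points of $\pi^{-1}(w)$ contribute $O(|t-w|^{-K(e-1)})$ to $\Phi$. So $\Phi$ has a pole of order at most $K\delta R_i$ at $w$. A non-zero rational function has as many poles as zeros. Hence $R_i\geqslant d'/2$.

This holds for all $i\leqslant n$. Using $n\geqslant6$ and $R_i<d'$, we get
\[2g-2=\sum_{j\leqslant n'}R_j-2d'\ \geqslant\ R_i+\Big(\frac{n-1}2-2\Big)d'\ \geqslant\ R_i+\frac{d'}2\ >\ \frac32R_i.\qedhere\]
\end{proof}

\subsection{End of the proof}

Choose a general point of $M'$, at which the $x_j$ and the images in $\PP^1$ of the points of $Z$ are finite, and none of these images is an $x_j$. Let $P\in X_x$ lie over a point of $Z$. The branch value $y=f(P)$ is locally a holomorphic function of $x_1,\dots,x_n$.

\step{Step 1: if $\partial y/\partial x_i\neq0$, then $\pi(P)=x_i$.} Let $x_i=t$ vary in a small disk. On the total space of $\X$ over this disk, let $\nu_f$ be the meromorphic vector field which projects to $\partial/\partial t$ and is tangent to the level sets of $f$. Define $\nu_\pi$ in the same way from $\pi$.

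The field $\nu_f$ is holomorphic where $f$ is unramified on the fibers. Near a ramification point we may write $f=a(t)+u^e$, and then
\[\nu_f=\frac{\partial}{\partial t}-\frac{a'(t)}{e\,u^{e-1}}\frac{\partial}{\partial u}.\]
So $\nu_f$ has a pole of order $e-1$ there if the branch value has non-zero derivative, and no pole otherwise. On the fiber $X_x$, it therefore has poles only over $x_i$ and over $Z$. Their total order is at most $(1+\varepsilon)d$, which is less than $\frac13(2g-2)$ by \eqref{eq:genus}. Likewise $\nu_\pi$ has poles only on $\pi^{-1}(x_i)$. Their total order is $R_i$, which is less than $\frac23(2g-2)$ by Lemma \ref{lem:ram}.

The difference $\nu_f-\nu_\pi$ is a meromorphic vector field tangent to $X_x$, with fewer than $2g-2$ poles. The tangent bundle has degree $2-2g$, so this difference is zero. If $\partial y/\partial x_i\neq0$, then $\nu_f$ has a pole of order $6$ at $P$. So $\nu_\pi$ has a pole at $P$ too, and $\pi(P)=x_i$.

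\step{Step 2: this happens for more than one index.} The function $y$ is equivariant under M\"obius transformations. Hence
\[\sum_{i=1}^nQ(x_i)\,\frac{\partial y}{\partial x_i}=Q(y)\]
for every polynomial $Q$ of degree at most $2$. If all the derivatives vanished except possibly the $i$-th, the choice $Q(z)=z-x_i$ would give $y=x_i$, which is false. So at least two derivatives are non-zero.

By Step 1, $\pi(P)$ is then equal to two different points $x_i$. This contradiction shows that $\rho$ is exotic. The other properties were established in Section \ref{sec:rep}, and $g$ tends to infinity with $p$. Theorem \ref{thm:main} is proved.\qed

\appendix
\part*{Appendix}
\section{Results taken from the literature}

\subsection{Deligne--Mostow theory}

The following facts concern the weights $(\mu_0,\mu,\dots,\mu)$. See [DeMo], [Mo], and the survey [Lo], whose Section 3 treats the extension in (A3).

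\begin{itemize}
\item[(A1)] The space $V$ has dimension $n-1$ and signature $(1,n-2)$. Its part of type $(1,0)$ is the positive line $\CC\omega$.

\item[(A2)] An embedded arc from $y$ to $x_i$, avoiding the other points, determines a negative line of $V$. We call a primitive vector $r\in\Lambda$ on this line a \emph{root}. Moving $y$ around $x_i$ along the arc acts as a complex reflection of order $\kappa$, which fixes $r^\perp$ pointwise. All such arcs are equivalent under homeomorphisms preserving $y$ and $x$, so all roots have the same norm. For two arcs which meet only at $y$, the intersection numbers of twisted cycles [KiYo] give
\[c(r,r')=\frac{\sin^2\pi\mu}{\sin^2\pi(\mu_0+\mu)}.\]
This equals $1$, $1$ and $1/4$ for $n=6$, $8$ and $10$.

\item[(A3)] The period map $(x,y)\mapsto[\omega]$ is a holomorphic submersion to the ball of positive lines. Since $(1-\mu_0-\mu)^{-1}=\kappa$ is an integer, it extends across $y=x_i$ to a holomorphic submersion to the ball in the coordinates $(x,\theta)$, where $y-x_i=\theta^\kappa$.

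\item[(A4)] Our three systems of weights satisfy Mostow's half-integrality condition: $(1-\mu_0-\mu)^{-1}\in\ZZ$ and $(1-2\mu)^{-1}\in\frac12\ZZ$. Hence the projective monodromy group is a lattice in $\mathrm{PU}(1,n-2)$.
\end{itemize}

\subsection{Groups}

\begin{itemize}
\item[(A5)] (Strong approximation, [MVW].) Let $\mathbf G$ be a simply connected, absolutely almost simple group over $\mathbb Q$. A finitely generated Zariski dense subgroup of $\mathbf G(\mathbb Q)$ surjects onto $\mathbf G(\FF_p)$ for almost all $p$. For $\mathbf G=\mathrm{SU}(\Lambda\otimes\mathbb Q)$ and large $p\equiv1\pmod N$, this finite group is $\mathrm{SL}(\Lambda/\pp\Lambda)$.

\item[(A6)] (Orderings, [De], [ShWi].) Every non-trivial braid is represented by a word in which the generator of lowest index occurs with exponents of one sign only. On a hyperbolic surface with one boundary component, the isotopy classes of arcs from a base point on the boundary to the punctures are totally ordered by their endpoints in the universal cover. The mapping class group relative to the boundary preserves this order.
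\end{itemize}

\subsection{Holomorphic families of curves}

Let $S$ be a smooth connected quasi-projective variety, and let $\varrho:\pi_1(S)\to\Mod(\Sigma_g)$ be a homomorphism, with $g\geqslant2$. Suppose that there is a non-constant $\varrho$-equivariant holomorphic map from the universal cover of $S$ to $\T_g$.

\begin{itemize}
\item[(A7)] The homomorphism $\varrho$ is irreducible [DPSo, Theorem 1.2].
\item[(A8)] There is no other $\varrho$-equivariant holomorphic map. This is the rigidity theorem of Imayoshi and Shiga [ImSh]; see [AAS] for bases of any dimension.
\end{itemize}

\section*{References}

\begin{description}
\item[{[AAS]}] S. Antonakoudis, J. Aramayona, J. Souto, \emph{Holomorphic maps between moduli spaces}, Ann. Inst. Fourier \textbf{68} (2018), 217--228.
\item[{[ALS]}] J. Aramayona, C. Leininger, J. Souto, \emph{Injections of mapping class groups}, Geom. Topol. \textbf{13} (2009), 2523--2541.
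\item[{[ArSo]}] J. Aramayona, J. Souto, \emph{Homomorphisms between mapping class groups}, Geom. Topol. \textbf{16} (2012), 2285--2341.
\item[{[BeSe]}] F. Benirschke, C. Serv\'an, \emph{Isometric embeddings of Teichm\"uller spaces are covering constructions}, Adv. Math. (2024).
\item[{[Ca]}] F. Castel, \emph{Geometric representations of the braid groups}, Ast\'erisque \textbf{378} (2016); arXiv:1104.3698.
\item[{[ChMu]}] L. Chen, A. Mukherjea, \emph{From braid groups to mapping class groups}, arXiv:2011.13020.
\item[{[De]}] P. Dehornoy, \emph{Braid groups and left distributive operations}, Trans. Amer. Math. Soc. \textbf{345} (1994), 115--150.
\item[{[DeMo]}] P. Deligne, G. D. Mostow, \emph{Monodromy of hypergeometric functions and non-lattice integral monodromy}, Publ. Math. IH\'ES \textbf{63} (1986), 5--89.
\item[{[DHMS]}] R. De Pool, P. Huxford, D. Minahan, J. Schillewaert, \emph{Rigidity of maps between configuration spaces}, arXiv:2607.05826.
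\item[{[DP]}] R. De Pool, \emph{Homomorphisms between pure mapping class groups}, arXiv:2410.18796.
\item[{[DPSo]}] R. De Pool, J. Souto, \emph{Holomorphic maps between moduli spaces II}, arXiv:2412.01257.
\item[{[Fa]}] B. Farb, \emph{Rigidity of moduli spaces and algebro-geometric constructions}, arXiv:2302.06369.
\item[{[HeLo]}] G. Heckman, E. Looijenga, \emph{The moduli space of rational elliptic surfaces}, Adv. Stud. Pure Math. \textbf{36} (2002), 185--248.
\item[{[ImSh]}] Y. Imayoshi, H. Shiga, \emph{A finiteness theorem for holomorphic families of Riemann surfaces}, in Holomorphic Functions and Moduli II, Springer (1988), 207--219.
\item[{[Iv]}] N. V. Ivanov, \emph{Subgroups of Teichm\"uller Modular Groups}, Transl. Math. Monogr. \textbf{115}, Amer. Math. Soc. (1992).
\item[{[KiYo]}] M. Kita, M. Yoshida, \emph{Intersection theory for twisted cycles}, Math. Nachr. \textbf{166} (1994), 287--304.
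\item[{[Lo]}] E. Looijenga, \emph{Uniformization by Lauricella functions: an overview of the theory of Deligne--Mostow}, arXiv:math/0507534.
\item[{[MaHa]}] C. Maclachlan, W. J. Harvey, \emph{On mapping-class groups and Teichm\"uller spaces}, Proc. London Math. Soc. \textbf{30} (1975), 496--512.
\item[{[Mi]}] J. Millson, \emph{On the first Betti number of a constant negatively curved manifold}, Ann. of Math. \textbf{104} (1976), 235--247.
\item[{[Mo]}] G. D. Mostow, \emph{Generalized Picard lattices arising from half-integral conditions}, Publ. Math. IH\'ES \textbf{63} (1986), 91--106.
\item[{[MVW]}] C. Matthews, L. Vaserstein, B. Weisfeiler, \emph{Congruence properties of Zariski-dense subgroups I}, Proc. London Math. Soc. \textbf{48} (1984), 514--532.
\item[{[ShWi]}] H. Short, B. Wiest, \emph{Orderings of mapping class groups after Thurston}, Enseign. Math. \textbf{46} (2000), 279--312.
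\item[{[Va]}] R. Vakil, \emph{Twelve points on the projective line, branched covers, and rational elliptic fibrations}, Math. Ann. \textbf{320} (2001), 33--54.
\end{description}

\end{document}
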